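\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sph}{\mathbb S}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\W}{\mathrm W}
\newcommand{\KQ}{\mathrm{KQ}}
\newcommand{\HZ}{\mathrm H\Z}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\Au}{A^u}
\newcommand{\pp}{\mathfrak p}
\newcommand{\etop}{\eta_{\mathrm{top}}}
\newcommand{\form}[1]{\langle #1\rangle}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\trdeg}{trdeg}
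\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{inputt}[theorem]{Input}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Pontryagin--Thom over Dedekind bases]{Pontryagin--Thom, purity, and
$\pi_0$ of the motivic sphere spectrum over Dedekind bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field, the Pontryagin--Thom map identifies $\pi_0$ of the motivic
sphere with the unit-decorated Burnside ring modulo the kernel of the Dress
map, that is, with the Grothendieck--Witt ring. We prove this for every
local ring of a smooth scheme over a Dedekind domain, and hence for all
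discrete valuation rings and all unramified regular local rings. No prime is
inverted and no residue field is excluded. Over a Dedekind domain $D$ itself
we show that $\pi_0$ maps onto $\GW(D)$, with kernel an explicit quotient of
$SK_1(D)/24$. Thus Morel's theorem holds over every ring of $S$-integers in
a global field, and fails over $D$ exactly when $SK_1(D)$ is not divisible
by $6$. The main tool is absolute purity for the sphere over discrete
valuation rings.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Morel's theorem}
For a commutative ring $R$ let $\Pi(R)=\Hom_{\SH(R)}(\sph,\sph)$ be the
endomorphism ring of the motivic sphere spectrum. Morel \cite{Morel12} proved
that $\Pi(k)\cong\GW(k)$ when $k$ is a field. Ormsby \cite{Ormsby}, following
Segal's computation in equivariant homotopy theory, gave the result a
geometric form: over an infinite perfect field of characteristic $\ne2$, every
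class is the Pontryagin--Thom class of a virtual \'etale algebra with a unit,
and trace forms detect all relations among these classes. This paper replaces
the field by a ring, possibly of mixed characteristic.

The case of a discrete valuation ring shows what has to be done. One
restricts to the fraction field, where the answer is known, and must control
the classes supported at the closed point. This takes three steps. First, a
purity theorem identifies the group of such classes with a stable homotopy
group of the residue field. Second, that group, which lies in the
\emph{first} stem, is computed, including its torsion at the characteristic.
Third, one decides which of its elements are residues. Locally they all are.
Globally some are not, and $SK_1$ accounts for those that bilinear forms
cannot see.

\subsection{The source}
We extend the definition of \cite{Ormsby} from fields to rings. By $\GW(R)$ we
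mean the group completion of the semiring of nondegenerate symmetric bilinear
forms on finitely generated projective $R$-modules.

\begin{definition}
Let $\Au(R)$ be the Grothendieck ring of pairs $(A,u)$, where $A$ is a finite
\'etale $R$-algebra and $u\in A^\times$; addition and multiplication come from
$\times$ and $\otimes_R$. The \emph{Dress map} $d\colon\Au(R)\to\GW(R)$ sends
$(A,u)$ to the form $(x,y)\mapsto\tr_{A/R}(uxy)$.
\end{definition}

The Pontryagin--Thom map $\PT\colon\Au(R)\to\Pi(R)$ is defined by \'etale
transfers in \S\ref{sec:pt}.

\subsection{Results}
Call a local ring \emph{admissible} if it is a filtered colimit of local
rings of smooth schemes over Dedekind domains. All fields and all discrete
valuation rings are admissible. By Popescu's theorem \cite{Popescu}, so is
every \emph{unramified} regular local ring $(R,\mathfrak m)$, meaning one that
contains a field or whose residue characteristic does not lie in
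$\mathfrak m^2$.

\begin{theorem}\label{thm:main}
For every admissible local ring $R$, the ring homomorphism
$\PT\colon\Au(R)\to\Pi(R)$ is surjective and its kernel is $\ker d$. Hence
\[
\Pi(R)\ \cong\ \Au(R)/\ker d\ \cong\ \GW(R).
\]
\end{theorem}

In particular the sheaf $\underline\pi_{0,0}(\sph)$ on smooth $\Z$-schemes is
the Grothendieck--Witt sheaf, already in the Zariski topology.

The global answer has a correction term. For a field $k$ put $e(k)=12$ if
$\chr k=2$ and $e(k)=24$ otherwise. For a Dedekind domain $D$ with fraction
field $F$ and residue fields $k(\pp)$ at the nonzero primes, let
\[
N(D):=\coker\Big(K_2(F)\xrightarrow{\ \text{tame symbols}\ }
\bigoplus_{\pp}k(\pp)^\times/e(k(\pp))\Big).
\]
Without the reductions the cokernel is $SK_1(D)$. So there are surjections
$SK_1(D)/24\to N(D)\to SK_1(D)/12$, and the first is bijective if
$2\in D^\times$.

\begin{theorem}\label{thm:global}
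For every Dedekind domain $D$, the degree $w$ of \S\ref{sec:degree} fits into
an exact sequence
\[
0\longrightarrow N(D)\longrightarrow\Pi(D)\xrightarrow{\ w\ }\GW(D)
\longrightarrow0 .
\]
Thus $w$ is an isomorphism if and only if $SK_1(D)/6=0$. It is an isomorphism
for the ring of integers of every number field, and more generally for every
ring of $S$-integers in a global field.
\end{theorem}

Both theorems rest on purity. Let $V$ be a discrete valuation ring with
uniformizer $\varpi$, closed point $i\colon\Spec k\to\Spec V$ and generic
point $j\colon\Spec K\to\Spec V$. Write $E\{n\}=\Gm^{\wedge n}\wedge E$ and
$\Psi=i^*j_*$. For $E\in\SH(V)$, multiplication by $1$ and by the symbol
$[\varpi]$ gives a natural map
\[
\theta_E=(1,[\varpi])\colon\ i^*E\oplus i^*E\{-1\}\longrightarrow\Psi(j^*E).
\]
We call $E$ \emph{pure} if $\theta_E$ is an equivalence. By the localization
sequence $i^!E\to i^*E\to\Psi(j^*E)$, this says that the boundary of
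$[\varpi]$ induces $\Sigma^{-2,-1}i^*E\simeq i^!E$. It is absolute purity for
$i$ in the sense of \cite{DJK}.

\begin{theorem}\label{thm:purity}
The sphere spectrum is pure over every discrete valuation ring.
\end{theorem}

One would like Theorem \ref{thm:main} for all regular local rings, and we do
not reach that. For a ramified regular local ring we prove
$\ker\PT=\ker d$ when $2$ is invertible or the dimension is at most $2$
(Proposition \ref{prop:all}), but surjectivity remains open.

\subsection{The dictionary}
The table lists what replaces each ingredient of \cite{Ormsby}.

\begin{center}\footnotesize
\begin{tabular}{lll}
\toprule
over a field & over a base & here\\
\midrule
framed point & \'etale transfer of $\form u$ & \S\ref{sec:pt}\\
Scheja--Storch degree & unit of hermitian $K$-theory & \S\ref{sec:degree}\\
(none) & first stem of the residue field & Prop.\ \ref{prop:stem}\\
(none) & purity at the closed point & Thm.\ \ref{thm:purity}\\
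Position Lemma & injectivity at the generic point & Prop.\ \ref{prop:inj}\\
$\PT$ factors through $d$ & the same, over any local ring &
Prop.\ \ref{prop:all}\\
(none) & the global defect $N(D)$ & Thm.\ \ref{thm:global}\\
\bottomrule
\end{tabular}
\end{center}

One aim of \cite{Ormsby} is to avoid Morel's computation. We use that
computation freely.

\subsection{Relation to other work}
The closest result is due to R\"ondigs \cite{Roendigs26}, who computes the
zeroth Milnor--Witt stem over $\Z$ and over $\Z_{(p)}$ for $p>5$. He treats
all weights, whereas we treat weight zero. He notes that his results do not
cover the homotopy sheaves or number rings such as $\Z[\sqrt{-5}]$; Theorems
\ref{thm:main} and \ref{thm:global} settle both matters in weight zero. We
share with him the strategy of comparing the sphere with hermitian $K$-theory,
which over fields goes back to \cite{RSO}. Earlier, Bachmann--\O stv\ae r
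\cite{BO} treated $2$-regular number rings containing $1/2$, after
localization at $2$. The introduction of \cite{Roendigs26} also reports a
result for discrete valuation rings with the odd residue characteristic
inverted, and work of Figini and Figini--\O stv\ae r over Dedekind bases,
which we have not seen. For regular local rings containing a field, compare
\cite[Thm.\ 10.12]{BHoy}.

Purity for the sphere is known rationally and in equal characteristic
\cite{DFJK}. Our proof in mixed characteristic depends on the Hopkins--Morel
isomorphism over all bases, recently proved by Bachmann--Hopkins \cite{BHop}.
That theorem reduces the question formally to the $\eta$-inverted sphere, for
which see \cite{Bachmann} when $2$ is invertible and the purity result
\cite[Cor.\ 5.10]{Roendigs26}. We handle the $\eta$-periodic part
independently, by a vanishing estimate for $\Psi$ that uses no Witt theory
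(Proposition \ref{prop:Psi}). The passage to characteristic $p$ by $\Psi$
follows Frankland--Spitzweck \cite{FS}. Computing on henselizations along the
closed fiber is an idea of Druzhinin--Kolderup--\O stv\ae r \cite{DKO1}, and
the reduction to Hilbert schemes in Lemma \ref{lem:lift} follows Hoyois
\cite[Lemma 16]{Hoyois21}.

\subsection{Conventions}
Fields count as Dedekind domains. A \emph{function field over $k$} is the
function field of a connected smooth $k$-scheme. For a motivic spectrum $E$ we
write $E(X)$ for its spectrum of sections over $X$, and we put
\[
\Pi_i^n(X):=\pi_i\big(\sph\{n\}(X)\big),
\]
so that $\Pi=\Pi^0_0$. These groups commute with filtered colimits of rings.
We use the classes $[u]\in\Pi^1_0$ and $\form u=1+\eta[u]\in\Pi$ of a unit
$u$, and the Hopf maps $\eta\in\Pi_0^{-1}$, $\nu\in\Pi_1^{-2}$ and
$\etop\in\Pi_1^0$. The Hopf maps are defined over $\Z$, and $\eta\nu=0$
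\cite{DI}. A spectrum $E$ over a field is \emph{connective} if $E\{n\}(L)$ is
connective for all $n$ and all function fields $L$; this is connectivity for
the homotopy $t$-structure. The main theorems that we quote are displayed as
Inputs. Several of them are at present available only as preprints.

\section{The Pontryagin--Thom map and the degree}

\subsection{Transfers}\label{sec:pt}
For $f\colon\Spec A\to\Spec R$ finite \'etale, the map
$f_*\sph\simeq f_\sharp\sph\to\sph$ induces a transfer
$\tr_{A/R}\colon\Pi(A)\to\Pi(R)$. Set
\[
\PT(A,u):=\tr_{A/R}\form u .
\]
Base change and the projection formula make $\PT$ a ring homomorphism,
natural in $R$. Over a field it is the map of \cite{Ormsby}, by the comparison
of transfers in \cite{EHKSY2}.

\begin{inputt}[Morel \cite{Morel05,Morel12}; Hoyois
{\cite[Thm.\ 1.9]{Hoyois14}}]\label{inp:morel}
Over any field $k$ the sphere is connective and $\Pi_0^*(k)=K^{MW}_*(k)$. In
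particular $\Pi_0^{-1}(k)\cong\W(k)$, and $\Pi(k)\cong\GW(k)$ by
$\form u\mapsto\form u$. Under this isomorphism $\PT$ corresponds to $d$.
\end{inputt}

\begin{inputt}[Generic injectivity \cite{Morel05}, {\cite[Thm.\ 1.3]{DKO2}}]
\label{inp:gersten}
Let $V$ be a field or a discrete valuation ring, with fraction field $K$. Let
$R$ be a local ring of a smooth $V$-scheme, with fraction field $F$. For every
$G\in\SH(K)$ the map $\pi_*G(R\otimes_VK)\to\pi_*G(F)$ is injective.
\end{inputt}

We will also need an elementary remark. Let $\cH$ be an $\A^1$-invariant
Nisnevich sheaf of spectra over a field, and $L$ a function field. Then,
naturally in $\cH$,
\begin{equation}\label{eq:retract}
(\Omega_{\Gm}\cH)(L)\ \text{ is a retract of }\ \cH(L(t)).
\end{equation}
Indeed, the summand $(\Omega_{\Gm}\cH)(L)$ of $\cH(L[t^{\pm1}])$ maps by an
equivalence to the cofiber of $\cH(L[t])\to\cH(L[t^{\pm1}])$. By excision this
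is also the cofiber of $\cH(L[t]_{(t)})\to\cH(L(t))$.

\subsection{The degree}\label{sec:degree}
Write $\GW^{[n]}_i$ for the homotopy symmetric Grothendieck--Witt groups of
\cite{CDH}.

\begin{inputt}[Hermitian $K$-theory]\label{inp:KQ}
There is a motivic ring spectrum $\KQ$ over $\Z$ with the following
properties, where $Q^n_i(X):=\pi_i(\KQ\{n\}(X))$.
\begin{enumerate}
\item[(a)] For $X$ regular noetherian of finite dimension,
$Q_i^n(X)=\GW^{[n]}_{i+n}(X)$. The spectrum $\KQ$ is pure over every discrete
valuation ring \cite{CHN}.
\item[(b)] Let $R$ be regular noetherian of finite dimension. The natural map
$\GW(R)\to Q_0^0(R)$ is bijective if $R$ is a localization of a smooth algebra
over a Dedekind domain \cite{Schlichting,HS}. It is also bijective if
$2\in R^\times$, and injective if $\dim R\le2$ \cite{CDH}.
\item[(c)] The unit $\sph\to\KQ$ takes $\form u$ to the class of the form
$uxy$ \cite[Rem.\ 5.9]{Hoyois24}, \cite{HL}.
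\end{enumerate}
\end{inputt}

For $R$ a localization of a smooth algebra over a Dedekind domain, the unit
therefore gives a natural ring homomorphism
\[
w\colon\Pi(R)\longrightarrow\GW(R),\qquad w\form u=\form u,
\]
which we call the \emph{degree}. For a field it is Morel's isomorphism.

\begin{lemma}\label{lem:Q}
Let $k$ be a field. Then $Q_1^{-2}(k)=0$.
\begin{enumerate}
\item[(a)] If $\chr k\ne2$, then $Q_1^0(k)$ is killed by $2$, and each of its
elements is the image of $(\form f+\epsilon)\etop$ for some $f\in k^\times$
and $\epsilon\in\{0,1\}$. Moreover $Q_1^{-1}(k)=\Z/2$, generated by the image
of $\eta\etop$.
\item[(b)] If $\chr k=2$, then $Q_1^0(k)=Q_1^{-1}(k)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the fiber sequences $\GW^{[n]}\to K\to\GW^{[n+1]}$, whose boundary is
multiplication by $\eta$, the formula $\GW_i^{[n]}=L_{i-n}$ for $i<0$, and the
vanishing of the odd symmetric $L$-groups of a field \cite{CDH,CHN}. They give
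$Q_1^{-2}(k)=L_1(k)=0$ and exact sequences
\begin{gather*}
\GW_0^{[-2]}(k)\to K_0(k)\to Q_1^{-1}(k)\to0,\\
\GW_1^{[-1]}(k)\to K_1(k)\to Q_1^0(k)\xrightarrow{\eta}Q_1^{-1}(k)\to K_0(k).
\end{gather*}
The first map in the first line takes the rank of a skew-symmetric form.

(a) These ranks are the even integers, so $Q_1^{-1}(k)=\Z/2$, and
multiplication by $\eta$ is onto it. Determinant and spinor norm identify
$Q_1^0(k)$, the abelianized stable orthogonal group, with
$\{\pm1\}\times k^\times/2$. The class $\form f\etop$ is the isometry of
$\form{f,f}$ that swaps the two basis vectors. This is a reflection, with
invariants $(-1,2f)$. So the listed elements exhaust $Q_1^0(k)$. In particular
$\etop$ generates it over $\GW(k)$, and therefore $\eta\etop\ne0$.

(b) Since $-1=1$, we have $\GW^{[n+2]}(k)\simeq\GW^{[n]}(k)$, compatibly up to
sign with the maps to $K(k)$. There is a skew-symmetric form of rank one, so
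$Q_1^{-1}(k)=0$. The class $[u]\in Q_0^1(k)=\GW_1^{[1]}(k)$ maps to
$u^{\pm1}\in K_1(k)$. So $\GW_1^{[-1]}(k)\to K_1(k)$ is onto, and
$Q_1^0(k)=0$.
\end{proof}

\section{The first stem of a field}

Since $\eta\nu=0$, Milnor $K$-theory acts on the multiples of $\nu$.

\begin{proposition}\label{prop:stem}
For every field $k$ and $n\in\{0,-1,-2\}$ there is an exact sequence
\[
0\to K^M_{n+2}(k)/e(k)\xrightarrow{\ \nu\ }\Pi_1^n(k)\to Q_1^n(k)\to0 .
\]
In particular $\nu$ has order $e(k)$, and $\eta\etop=0$ in characteristic $2$.
\end{proposition}

This is assembled from known computations. Let $\Ext^{s,2q}$ be the
$E_2$-term of the classical Adams--Novikov spectral sequence. Recall
\cite{Ravenel} that these groups are finite except for $\Ext^{0,0}=\Z$, that
they vanish for $s>q$, that $\Ext^{q,2q}=\Z/2$ for $q\ge1$, and that
$\Ext^{q-1,2q}=0$ except for $\Ext^{1,4}=\Z/12$.

\begin{inputt}[Away from the characteristic]\label{inp:RSO}
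Let $k$ be a field, and invert its exponential characteristic.
\begin{enumerate}
\item[(a)] Proposition \ref{prop:stem} holds if $\chr k\ne2$
\cite[Thm.\ 5.5]{RSO}, \cite[Thm.\ 2.5]{Roendigs20}.
\item[(b)] The $q$th slice of $\sph$ is
$\bigoplus_s\Sigma^{2q-s,q}\mathrm H\Ext^{s,2q}$ \cite[Thm.\ 2.12]{RSO}. If
$k$ is perfect of finite cohomological dimension, then the slice spectral
sequences of $\sph$ and $\sph/2$ converge strongly on every function field
over $k$ \cite{Levine}.
\end{enumerate}
\end{inputt}

\begin{inputt}[Bachmann--Hopkins {\cite[\S1.2]{BHop}}]\label{inp:BH}\
\begin{enumerate}
\item[(a)] Over any scheme, $\mathrm{MGL}/(t_1,t_2,\dots)\simeq\HZ$. In
particular $\HZ$ is cellular.
\item[(b)] For a field $k$ of characteristic $p>0$,
\[
\pi_{**}(\sph^\wedge_p)(k)\cong\Ext^{*,*}_{(p)}\otimes_{\Z[\eta]}
K^{MW}_*(k)^\wedge_p .
\]
Here $\Ext^{s,2q}\otimes K^{MW}_m$ contributes to
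$\pi_{q-s}\sph^\wedge_p\{m-q\}(k)$.
\end{enumerate}
\end{inputt}

\begin{proof}[Proof of Proposition \ref{prop:stem}]
We first show that $12$ divides the order of $\nu$ over every field. Let the
base be $\Z$ or a field, and let $C$ be the cone of a class
$x\in\Pi_1^{-2}$. Then $\mathrm{KGL}^{0,0}(C)$ is an extension of $\Z$ by
$\Z$. The weight-two Chern character of a lift of $1$ lies in
$H^{4,2}(C;\Q)=\Q$ and is well defined modulo $\Z$. This $e$-invariant is
additive in $x$, and it commutes with base change and with complex
realization. Over $\C$ it takes the value $\pm1/12$ on $\nu$ \cite{Adams}.
Hence it does so over $\Z$, and then over every field.

We check exactness after localizing at each prime $\ell$. By Input
\ref{inp:RSO}(a), we may assume that $\chr k=p>0$ and that either $\ell=p$, or
$p=2$ and $\ell$ is odd. In both cases $Q_1^n(k)_{(\ell)}=0$ by Lemma
\ref{lem:Q}, and $e(k)$ has the same $\ell$-part as $12$. It suffices to
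construct injections
\begin{equation}\label{eq:embed}
\Pi_1^n(k)_{(\ell)}\hookrightarrow\big(K^M_{n+2}(k)/12\big)_{(\ell)},
\qquad n=0,-1,-2,
\end{equation}
compatible with multiplication by symbols. For then $\nu$ maps to a generator
when $n=-2$, by the first paragraph, and so its multiples fill the target for
each $n$.

\emph{The case $\ell=p$.} Rationally $\sph$ is $\mathrm H\Q$ over $k$
\cite[\S16.2]{CD}, and $H^{n-1,n}(k;\Q)=0$ for $n\le0$. So
$T:=\Pi_1^n(k)_{(p)}$ is a torsion group. The torsion-free group
$\Hom(\Z/p^\infty,T)$ is a quotient of $\pi_2\sph_p^\wedge\{n\}(k)$, which is
torsion by Input \ref{inp:BH}(b). Hence it vanishes, and $T$ has no nonzero
divisible subgroup. It follows that
\[
T\hookrightarrow\Ext_\Z(\Z/p^\infty,T)\hookrightarrow
\pi_1\sph_p^\wedge\{n\}(k)=\Ext^{1,4}_{(p)}\otimes K^M_{n+2}(k),
\]
which is \eqref{eq:embed}.

\emph{The case $p=2$, $\ell$ odd.} By continuity we may take $k$ to be a
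function field over $\F_2$ and apply Input \ref{inp:RSO}(b). The terms
contributing to $\Pi_1^n(k)$ are $H^{n-1+2q-s,\,n+q}(k;\Ext^{s,2q})$, and they
vanish unless $q-s\le1$. At $\ell$ this leaves $(s,q)=(0,0)$ and $(1,2)$. The
zero slice contributes neither a term nor a differential, since
$H^{n-1,n}(k)=H^{n-2,n}(k)=0$ for $n\le0$. The first slice vanishes at $\ell$.
So $\Pi_1^n(k)_{(\ell)}$ embeds in the term with $(s,q)=(1,2)$, which is
\eqref{eq:embed}.

Finally $\Pi_1^{-1}(\F_2)=\F_2^\times/12=0$, so $\eta\etop=0$ in
characteristic $2$.
\end{proof}

\section{Purity: the sphere at a closed point}\label{sec:purity}

We prove Theorem \ref{thm:purity}, keeping the notation
$V,\varpi,k,K,\Psi$ of the introduction. Purity for motivic cohomology will
force $\eta$ to act invertibly on the cofiber of $\theta_\sph$. We will also
show that, modulo $2$, the homotopy groups of this cofiber vanish in large
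weight. The two properties together force it to be zero. The work lies in
carrying the vanishing across $\Psi$, and for this we need a formula for $i^*$.

\subsection{Lifting simplices}
A \emph{framed presheaf} is a presheaf on the $\infty$-category of
tangentially framed correspondences that takes finite sums to products. We
write $h^{\mathrm{fr}}(X)$ for the one represented by $X$, and
$h^{\mathrm{nfr}}(X)$ for the presheaf of normally framed correspondences to
$X$. Put $L_{\A^1}\cF=|\cF(-\times\Delta^\bullet)|$.

\begin{inputt}[Framed transfers]\label{inp:fr}\
\begin{enumerate}
\item[(a)] Over any base, motivic spectra are equivalent to $\Gm$-spectra in
$\A^1$-invariant framed Nisnevich sheaves of spectra, compatibly with pullback
\cite[Thm.\ 18]{Hoyois21}.
\item[(b)] For $X$ smooth and affine over an affine base,
$h^{\mathrm{nfr}}(X)$ is a filtered colimit of smooth quasi-projective
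schemes, and $L_{\A^1}h^{\mathrm{nfr}}(X)\to L_{\A^1}h^{\mathrm{fr}}(X)$ is an
equivalence on affine schemes \cite[\S5.1, Cor.\ 2.3.25]{EHKSY}.
\item[(c)] Over any field, the motivic localization of a framed presheaf of
spectra $\cF$ is $L_{\mathrm{Nis}}L_{\A^1}\cF$. For perfect fields see
\cite{GP,EHKSY}. The imperfect case is due to Druzhinin \cite{Druzhinin}; see
\cite[\S2.2]{DKO2}.\footnote{The imperfect case is used only for valuation
rings of mixed characteristic with imperfect residue field. Our applications
to number rings and to unramified regular local rings do not invoke it.}
\end{enumerate}
\end{inputt}

Sheaves are determined by their values on affine schemes, so we work with
framed presheaves on smooth affine schemes. These are the sifted colimits of
the $h^{\mathrm{fr}}(X)$ with $X$ affine. We evaluate them on ind-smooth
algebras by taking filtered colimits. Let $\cF\mapsto\bar\cF$ be the pullback
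of framed presheaves of spaces from $V$ to $k$. It preserves colimits, sends
$h^{\mathrm{fr}}(X)$ to $h^{\mathrm{fr}}(X_k)$, and comes with natural maps
$\cF(Y)\to\bar\cF(Y_k)$. Finite sums and products of framed presheaves agree,
so it also preserves grouplike objects, that is, presheaves of connective
spectra.

Let $L$ be a function field over $k$. Smooth $k$-schemes lift Zariski locally
to $V$. So $L$ is the residue field of the local ring $O$ of a smooth
$V$-scheme at a generic point of its closed fiber, and
\begin{equation}\label{eq:trdeg}
\trdeg(O[1/\varpi]/K)=\trdeg(L/k).
\end{equation}
Let $B_b$ be the henselization of $O[t_0,\dots,t_b]/(\sum t_r-1)$ along
$\varpi$. These rings form a simplicial ind-smooth $V$-algebra $B_\bullet$,
and $\bar B_\bullet=B_\bullet/\varpi$ is the coordinate ring of
$\Delta_L^\bullet$.

\begin{lemma}[Lifting]\label{lem:lift}
For every framed presheaf of spaces $\cF$ over $V$, the map
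$|\cF(B_\bullet)|\to|\bar\cF(\Delta^\bullet_L)|$ is an equivalence.
\end{lemma}

\begin{proof}
Both sides commute with sifted colimits, so we may assume
$\cF=h^{\mathrm{fr}}(X)$ with $X$ smooth affine. We must then show that
$|H(B_\bullet)|\to|H(\bar B_\bullet)|$ is an equivalence for
$H=h^{\mathrm{fr}}(X)$.

In each of the simplicial rings $B_\bullet$ and $\bar B_\bullet$ an edge joins
$0$ to $1$, so both are contractible. The functors $H\mapsto|H(B_\bullet)|$
and $H\mapsto|H(\bar B_\bullet)|$, on presheaves without transfers, preserve
colimits and finite products and take $\A^1$ to a point. Hence they invert
$L_{\A^1}$-equivalences of presheaves on affine schemes. By Input
\ref{inp:fr}(b) we may thus assume that $H$ is a smooth quasi-projective
$V$-scheme. Replacing $H$ by a Jouanolou torsor, which is again an
$L_{\A^1}$-equivalence on affine schemes, we may assume that $H$ is affine.

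The map $B_\bullet\to\bar B_\bullet$ is a surjection of contractible
simplicial abelian groups, hence a trivial Kan fibration. So, with $M_b$
denoting matching objects, the ring map
\[
B_b\longrightarrow C_b:=\bar B_b\times_{M_b\bar B}M_bB
\]
is onto. Its kernel lies in $\varpi B_b$ and is therefore a henselian ideal.
As $H$ is smooth and affine, $H(B_b)\to H(C_b)$ is onto \cite{Elkik}. Since
$H$ preserves limits of rings, this says that
$H(B_\bullet)\to H(\bar B_\bullet)$ is a trivial Kan fibration.
\end{proof}

\subsection{Vanishing in large weight}

\begin{definition}
A motivic spectrum $E$ over a field $\kappa$ is \emph{weight-bounded} if for
each $r$ there is a constant $c$ such that $\pi_rE\{n\}(L)=0$ for all function
fields $L$ over $\kappa$ and all $n>c+\trdeg(L/\kappa)$.
\end{definition}

This property passes to finite sums, cofibers and twists. A weight-bounded
spectrum on which $\eta$ is invertible vanishes on all function fields in all
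weights, and so is zero by Input \ref{inp:gersten}.

\begin{lemma}\label{lem:moore}
Let $\kappa$ be a field that is not formally real and has finite
transcendence degree over its prime field. Then $\sph/2$ is weight-bounded
over $\kappa$.
\end{lemma}

\begin{proof}
Suppose $\chr\kappa\ne2$. The field $\kappa$ has finite cohomological
dimension, and
$\mathrm{cd}_2L\le\mathrm{cd}_2\kappa+\trdeg(L/\kappa)$. By Input
\ref{inp:RSO}(b), the slices of $\sph/2$ are finite sums of spectra
$\Sigma^{t,q}\HZ/2$ with $t\ge0$. Such a summand contributes
$H^{n-r+t,\,n+q}(L;\Z/2)$ to $\pi_r(\sph/2)\{n\}(L)$. By the Milnor
conjecture this group is zero or an \'etale cohomology group of the same
degree, so it vanishes for $n>r+\mathrm{cd}_2L$. We conclude by convergence of
the slice spectral sequence. In positive characteristic, apply convergence
over the prime field to the finitely generated subfields of $L$ and pass to
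the colimit.

Suppose $\chr\kappa=2$. For $m>\trdeg(L/\F_2)$ we have $I^m(L)=0$, and
$K^M_m(L)$ is uniquely $2$-divisible \cite{Kato,Izhboldin}. Hence
$K^{MW}_m(L)$, the fiber product of these two groups over $I^m/I^{m+1}$, has
trivial $2$-completion. Input \ref{inp:BH}(b) now shows that
$\sph_2^\wedge\{n\}(L)=0$ for $n>\trdeg(L/\F_2)$.
\end{proof}

\begin{proposition}\label{prop:Psi}
If $G\in\SH(K)$ is connective, then $\Psi G$ is connective. If $G$ is also
weight-bounded, then so is $\Psi G$.
\end{proposition}

\begin{proof}
\emph{Step one: a connective model.} By Input \ref{inp:fr}(a), $j_*G$ is a
$\Gm$-spectrum whose $m$th level is the framed sheaf $Y\mapsto G\{m\}(Y_K)$.
Let $\cF_m$ be the sectionwise connective cover of this level. It is a framed
presheaf. By Input \ref{inp:gersten}, taking the cover changes nothing on
local rings of smooth $V$-schemes, so the sheafification of $\cF_m$ is the
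$m$th level again. Hence the pullback of that level to $k$ is the motivic
localization $\cH_m$ of $\bar\cF_m$. Pullback of $\Gm$-spectra is levelwise
pullback followed by spectrification, so
\[
(\Psi G)\{n\}(L)=\colim_m\,(\Omega_{\Gm}^{m-n}\cH_m)(L).
\]

\emph{Step two: passage to characteristic of $K$.} Fix $L$, $n$ and $m\ge n$.
Put $\delta=\trdeg(L/k)$ and $L'=L(x_1,\dots,x_{m-n})$, and form $O$ and
$B_\bullet$ for $L'$. By \eqref{eq:retract}, the $m$th term of the colimit is
a retract of $\cH_m(L')$. By Input \ref{inp:fr}(c) and Lemma \ref{lem:lift},
\[
\cH_m(L')\simeq|\bar\cF_m(\Delta^\bullet_{L'})|\simeq|\cF_m(B_\bullet)| .
\]
This spectrum is connective, which proves the first assertion. Its $r$th
homotopy group has a finite filtration by subquotients of the groups
\begin{equation}\label{eq:terms}
\pi_{r-b}\,G\{m\}\big(B_b[1/\varpi]\big),\qquad0\le b\le r .
\end{equation}

\emph{Step three: counting dimensions.} Let $G$ be weight-bounded, and choose
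a constant $c$ that works for all of $\pi_0,\dots,\pi_r$. Assume
$n>c+r+\delta$. The scheme $\Spec B_b[1/\varpi]$ is a cofiltered limit of
affine schemes $Y$ \'etale over $\A^b_{O[1/\varpi]}$. By \eqref{eq:trdeg}, the
generic points of such a $Y$ have transcendence degree $\delta+(m-n)+b$ over
$K$, and
\[
c+\delta+(m-n)+b<m .
\]
So, by Input \ref{inp:gersten}, the Zariski homotopy sheaves of $G\{m\}$ on
$Y$ vanish in degrees $\le r$. Since $\dim Y\le b$, the descent spectral
sequence gives $\pi_{r-b}G\{m\}(Y)=0$. Thus the groups \eqref{eq:terms}
vanish. The condition on $n$ does not involve $m$, so
$\pi_r(\Psi G)\{n\}(L)=0$ for $n>c+r+\delta$.
\end{proof}

\subsection{Proof of purity}

\begin{inputt}[Spitzweck \cite{Spitzweck}]\label{inp:HZ}
Over a discrete valuation ring of mixed characteristic, $\HZ$ represents
motivic cohomology and restricts to $\HZ$ on both fibers, and
$i^!\HZ\simeq\Sigma^{-2,-1}\HZ$.
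\end{inputt}

It follows that $\HZ$ is pure. Indeed, endomorphisms of $\HZ=s_0\sph$ over $k$
are integers, and the boundary of $[\varpi]$ generates the group
$K^\times/V^\times$ of classes of bidegree $(2,1)$ supported at the closed
point.

\begin{proof}[Proof of Theorem \ref{thm:purity}]
Purity asserts that, for all smooth $V$-schemes $X$ and all $n$, the boundary
of $[\varpi]$ identifies $\Sigma^{-1}\sph\{n-1\}(X_k)$ with the fiber of
$\sph\{n\}(X)\to\sph\{n\}(X_K)$. This assertion is compatible with filtered
colimits of pairs $(V,\varpi)$. By Nisnevich excision it may be checked over
the henselization of $V$.

Suppose that $V$ contains a prime field $k_0$. The map $k_0[t]\to V$,
$t\mapsto\varpi$, is regular, because $k_0$ is perfect and $\varpi$ is not a
proper power in $K$. So it is ind-smooth \cite{Popescu}, and the assertion
follows from homotopy purity for $0\in\A^1_{k_0}$. This is the argument of
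\cite{DFJK}.

Now let $V$ have mixed characteristic $(0,p)$. It is the union of the discrete
valuation rings $V\cap K'$, where $K'\ni\varpi$ runs over the finitely
generated subfields of $K$. So we may assume that $\trdeg(K/\Q)$ is finite and
that $V$ is henselian. Then $\trdeg(k/\F_p)$ is finite. The polynomial
$x^2+x+2p$ has a root in $V$, so $1-8p$ is a square and $K$ is not formally
real. Thus Lemma \ref{lem:moore} applies to both $K$ and $k$.

Let $P$ be the cofiber of $\theta_\sph$. By Proposition \ref{prop:Psi} and
Lemma \ref{lem:moore}, $P$ is connective and $P/2$ is weight-bounded.

For $E\in\SH(V)$ there is a natural map from $P\wedge i^*E$ to the cofiber of
$\theta_E$. It is an equivalence when $E$ is a sphere, and both sides preserve
colimits. So it is an equivalence for all cellular $E$. By Inputs
\ref{inp:BH}(a) and \ref{inp:HZ} we obtain $P\wedge\HZ=0$.

Suppose $P/\eta\ne0$, and let $M$ be its lowest nonzero homotopy module. The
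map $\sph/\eta\to\HZ$ of connective spectra is an isomorphism on zeroth
homotopy modules. So $M/\eta$ is a homotopy module of $(P/\eta)\wedge\HZ=0$,
and $M=\eta M$. But $\eta^2$ kills the homotopy modules of any spectrum of the
form $P/\eta$. Hence $M=0$, a contradiction.

So $\eta$ is invertible on $P$, and hence on $P/2$. Being weight-bounded,
$P/2$ is zero. Finally $4\eta=0$ in $\Pi_0^{-1}(\F_p)=\W(\F_p)$. As $4\eta$
acts invertibly on $P$, we conclude that $P=0$.
\end{proof}

Consequently, for $X$ essentially smooth over $V$ there is a long exact
sequence
\begin{equation}\label{eq:loc}
\Pi_{r+1}^n(X_K)\xrightarrow{\partial}\Pi_{r+1}^{n-1}(X_k)\to\Pi_r^n(X)\to
\Pi_r^n(X_K)\xrightarrow{\partial}\Pi_r^{n-1}(X_k).
\end{equation}
For a class $x$ on $X$ with restriction $\bar x$ to $X_k$, the residue
satisfies
\begin{equation}\label{eq:res}
\partial(x)=0,\qquad\partial([\varpi]x)=\bar x .
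\end{equation}
By Input \ref{inp:KQ}(a) the same holds with $Q$ in place of $\Pi$, compatibly
with the unit map.

\section{Marks: the degree is an isomorphism locally}

\begin{proposition}\label{prop:inj}
Let $R$ be a local ring of a smooth scheme over a Dedekind domain, with
fraction field $F$. Then $\Pi(R)\to\Pi(F)$ is injective.
\end{proposition}

\begin{proof}
If the closed point of $R$ lies over the generic point of the base, this is
Input \ref{inp:gersten}. Otherwise we may take the base to be a discrete
valuation ring $V$ whose uniformizer $\varpi$ is not a unit in $R$. Then
$\bar R=R/\varpi$ is a local ring of a smooth $k$-scheme. The map
$\Pi(R[1/\varpi])\to\Pi(F)$ is injective by Input \ref{inp:gersten}. So, by
\eqref{eq:loc}, it suffices to show that
\[
\partial\colon\Pi_1^0(R[1/\varpi])\to\Pi_1^{-1}(\bar R)
\]
is onto. By \eqref{eq:res} it is enough to lift each
$z\in\Pi_1^{-1}(\bar R)$ to $R$.

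Let $L$ be the fraction field of $\bar R$ and put $e=e(k)$. By Proposition
\ref{prop:stem} and Lemma \ref{lem:Q},
\[
z|_L=[f]\nu+\epsilon\,\eta\etop\qquad\text{for some }f\in L^\times,\
\epsilon\in\{0,1\}.
\]
Let $y$ be a height-one prime of $\bar R$. The residue of $z|_L$ at $y$ is
zero, since $z$ is defined on $\bar R$. By \eqref{eq:res} that residue is
$v_y(f)\nu$. As $\nu$ has order $e$ over $k(y)$, the valuation $v_y(f)$ is
divisible by $e$. The ring $\bar R$ is factorial, so $f=\bar ug^e$ with
$\bar u\in\bar R^\times$ and $g\in L^\times$, and $[f]\nu=[\bar u]\nu$. By
Input \ref{inp:gersten} over $k$ we get $z=[\bar u]\nu+\epsilon\,\eta\etop$ on
$\bar R$. Units of $\bar R$ lift to units of $R$, so $z$ lifts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Over any local ring, $\GW(R)$ is generated by the forms $\form u$. Indeed, for
any form $b$ the reduction of $b\perp\form1$ to the residue field is not
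alternating, so it has an orthogonal basis, which lifts by Gram--Schmidt. In
particular $d$ is onto.

The functors $\Au$, $\GW$ and $\Pi$ commute with filtered colimits. So we may
assume that $R$ is as in Proposition \ref{prop:inj}. Since
$w\form u=\form u$, the degree $w$ is onto. The composite
\[
\Pi(R)\xrightarrow{w}\GW(R)\to\GW(F)\cong\Pi(F)
\]
is injective by Proposition \ref{prop:inj}. Hence $w$ is bijective and
$\GW(R)\to\GW(F)$ is injective. The identity $w\circ\PT=d$ can therefore be
checked over $F$, where it is Input \ref{inp:morel}. So $\PT=w^{-1}\circ d$ is
onto, with kernel $\ker d$.
\end{proof}

\section{Dedekind domains}

Over a Dedekind domain the residues at different primes cannot be prescribed
independently. We compare the resulting cokernels for $\sph$ and for $\KQ$.

\begin{proof}[Proof of Theorem \ref{thm:global}]
Choose a uniformizer at each nonzero prime $\pp$. The fiber of
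$\sph(D)\to\sph(F)$ is the sum of the fibers for the local rings $D_\pp$. So
\eqref{eq:loc} gives an exact sequence $0\to C_\Pi\to\Pi(D)\to U_\Pi\to0$,
where
\[
C_\Pi=\coker\Big(\Pi_1^0(F)\xrightarrow{\partial_\Pi}
\bigoplus_\pp\Pi_1^{-1}(k(\pp))\Big),\qquad
U_\Pi=\ker\Big(\Pi(F)\to\bigoplus_\pp\Pi_0^{-1}(k(\pp))\Big).
\]
It maps to the analogous sequence $0\to C_Q\to\GW(D)\to U_Q\to0$.

For every field, $\Pi_0^0\to Q_0^0$ is bijective, and by \eqref{eq:retract} so
is $\Pi_0^{-1}\to Q_0^{-1}$. Hence $U_\Pi\cong U_Q$. Thus $w$ has the same
kernel and cokernel as $C_\Pi\to C_Q$.

The residues map the sequence of Proposition \ref{prop:stem} for $F$ and $n=0$
to the sum of the sequences for $k(\pp)$ and $n=-1$. For units $u,v$ at $\pp$
we have $\partial([u][v]\nu)=0$ and $\partial([\varpi][u]\nu)=[\bar u]\nu$. So
on the multiples of $\nu$ the residue is the tame symbol. The snake lemma
yields
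\[
\ker\partial_\Pi\to\ker\partial_Q\to N(D)\to C_\Pi\to C_Q\to0 ,
\]
and it remains to show that the first map is onto.

If $\chr F=2$ then $Q_1^0(F)=0$ and there is nothing to prove. Otherwise,
Lemma \ref{lem:Q}(a) lifts a given element of $\ker\partial_Q$ to a class
$x=(\form f+\epsilon)\etop$. Fix $\pp$ and write $f=u\varpi^a$ with $u$ a unit
at $\pp$. Since $\form{\varpi^2}=1$ and $\form\varpi=1+[\varpi]\eta$, formula
\eqref{eq:res} gives
\begin{equation}\label{eq:parity}
\partial_\pp x=\begin{cases}0&a\text{ even},\\
\form{\bar u}\,\eta\etop&a\text{ odd}.\end{cases}
\end{equation}
If $\chr k(\pp)=2$, this is zero by Proposition \ref{prop:stem}. If
$\chr k(\pp)\ne2$, then $\form{\bar u}\eta\etop$ is nonzero in
$Q_1^{-1}(k(\pp))$. As the image of $x$ lies in $\ker\partial_Q$, the exponent
$a$ must be even, and again $\partial_\pp x=0$. So $x\in\ker\partial_\Pi$,
which proves exactness.

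The group $N(D)$ is killed by $24$, and $N(D)/6=SK_1(D)/6$. So it vanishes if
and only if $SK_1(D)/6$ does. For rings of $S$-integers in global fields,
$SK_1=0$ by Bass--Milnor--Serre \cite{BMS}.
\end{proof}

\begin{example}
Let $D=\Z[\sqrt{-5}]$. Formula \eqref{eq:parity} shows that
$C_Q=\mathrm{Pic}(D[1/2])/2$. This is zero, because the prime over $2$
generates the class group. So $\Pi(D)=\GW(D)$ consists of the classes in
$\GW(F)$ all of whose second residues vanish. The determinant maps its
rank-zero part onto the group $\{\pm1,\pm2\}$ of square classes with even
valuations. A class in the kernel has trivial Hasse invariant away from the
unique dyadic prime, hence everywhere by reciprocity. It is then zero, as $F$
has no real place. Therefore
\[
\Pi(\Z[\sqrt{-5}])\cong\Z\oplus\Z/2\oplus\Z/2 .
\]
\end{example}

\begin{example}
For $D=\R[x,y]/(x^2+y^2-1)$ one has $SK_1(D)=\Z/2$ \cite[\S13]{Milnor}, so
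$\ker w=\Z/2$. The nonzero element is the class $[-1]\nu$, pushed forward from
a real point of the circle. Locality is therefore needed for the isomorphism
in Theorem \ref{thm:main}.
\end{example}

\section{Complements}

\subsection{Arbitrary local rings}
Every local ring is a quotient of an admissible one. This lets us extend the
factorization of $\PT$ through $d$, proved for fields in \cite[\S5]{Ormsby},
to all local rings.

\begin{proposition}\label{prop:all}
For every local ring $R$ there is a ring homomorphism
$s\colon\GW(R)\to\Pi(R)$ with $\PT=s\circ d$. If $R$ is regular, and either
$2\in R^\times$ or $\dim R\le2$, then $s$ is injective and $\ker\PT=\ker d$.
\end{proposition}

\begin{proof}
For admissible rings, Theorem \ref{thm:main} provides $s$, and it is natural
because $s\form u=\form u$. In general, an invertible symmetric matrix $M$
over $R$ defines a local homomorphism $O\to R$, where $O$ is a local ring of
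the smooth $\Z$-scheme of such matrices. Define $s(M)$ by applying $s$ to the
universal matrix over $O$ and mapping to $\Pi(R)$. This is natural for local
homomorphisms, and it agrees with the earlier $s$ when $R$ is admissible.

Write $R$ as a quotient of a polynomial ring over $\Z$, and let $\tilde R$ be
the henselization of that ring along the kernel. Then $\tilde R$ is local and
ind-smooth over $\Z$, hence admissible. Invertible matrices, symmetric or not,
lift from $R$ to $\tilde R$. So do finite \'etale algebras and their units.
Invariance of $s$ under congruence, its compatibility with $\perp$ and
$\otimes$, and the identity $\PT=s\circ d$ therefore follow from the same
statements over $\tilde R$.

For $R$ regular, the composite $\GW(R)\to\Pi(R)\to Q_0^0(R)$ agrees on the
generators $\form u$ with the map of Input \ref{inp:KQ}(b). Under the stated
hypotheses that map is injective.
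\end{proof}

Some regularity is needed for injectivity. Over
$\F_2[\varepsilon]/\varepsilon^2$ the forms $\form{1+\varepsilon}$ and
$\form1$ have different determinants. They have the same image in $\Pi$,
because $\SH$ is insensitive to nilpotents.

\subsection{The ramified case}
For ramified regular local rings of dimension at least $2$ that are not
admissible, we do not know whether $\PT$ is onto. Our argument would need
purity in higher codimension and a substitute for Input \ref{inp:gersten}. The
second requirement cannot be met for all cohomology theories: over such rings
Gersten injectivity fails for $K$-theory with finite coefficients
\cite{Feld}, and integral counterexamples are given in \cite{OpenAI}.

\end{document}
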